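\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\comp}{\mathbb{C}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\avg}{\operatorname{avg}}
\title{Sub-Finsler conformal Lichnerowicz--Obata conjecture\\ without equiregularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We extend the Finsler Lichnerowicz--Obata theorem to sub-Finsler metrics on all
bracket-generating distributions of rank at least three, with arbitrary
singularities of the growth vector, and on nowhere involutive distributions of
rank two. If the conformal group is essential, then either the manifold is
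conformal to a nilpotent cone on which the group acts by homotheties, or it is
a sphere and the metric is sub-Riemannian. In each odd dimension $n\ge5$,
infinitely many such spheres occur.
\end{abstract}

\section{Definitions and results}

A \emph{sub-Finsler metric} on a smooth $n$-manifold $M$ consists of a smooth
bracket-generating subbundle $D\subseteq TM$ of rank $k$ and a function
$F:D\to\R_{\ge0}$. We require that $F$ be smooth and positive off the zero
section, and convex and positively homogeneous of degree one on each fibre.
Such a function on a vector space will be called a norm; it need not be
symmetric or strictly convex. The metric is \emph{Finsler} if $D=TM$, and
\emph{sub-Riemannian} if all these norms are Euclidean.

Let $D^i_x$ be spanned by the values at $x$ of the brackets of length at most
$i$ of sections of $D$. The dimensions of these spaces form the \emph{growth
vector} at $x$, and the first $i$ with $D^i_x=T_xM$ is the \emph{step}. A point
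is \emph{regular} if the growth vector is constant near it. Regular points form
an open dense set; if all points are regular, $D$ is \emph{equiregular}. We do
not assume this. Our only hypothesis will be
\begin{equation}\tag{$*$}
\dim D^2_x\ge3\qquad\text{for all }x\in M .
\end{equation}
It holds automatically when $k\ge3$.

A diffeomorphism $f$ is \emph{conformal} if it preserves the distributions and
multiplies the metric by a positive function $\lambda_f$. It is a
\emph{homothety} if $\lambda_f$ is constant. The group $\Conf(M)$ of conformal
diffeomorphisms carries the topology of $C^\infty_{\rm loc}$ convergence of
maps and their inverses. It is \emph{essential} if it preserves no metric
$\lambda F$ with $\lambda$ smooth and positive. Here are the spaces which
appear in the theorem.

\begin{example}[Sub-Minkowski spaces]\label{mink}
Let $C$ be diffeomorphic to $\R^n$. Let $Y_1,\dots,Y_k$ be complete
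bracket-generating vector fields on $C$ which generate a nilpotent Lie algebra,
and assume that there is a smooth map $\pi:C\to\R^k$ with
$Y_i\pi_a=\delta_{ia}$. Given a norm on $\R^k$, put
$F(\sum\xi_iY_i)=\|\xi\|$. We call $C$ a \emph{sub-Minkowski space}. It is a
\emph{cone} if there is a group of diffeomorphisms $\delta_t$, $t>0$, with a
common fixed point and with $(\delta_t)_*Y_i=tY_i$. For $k=n$ these are just
the Minkowski spaces. Carnot groups with left-invariant norms are cones, and so
are the nilpotent approximations at singular points.
\end{example}

\begin{example}[Complex ellipsoids]\label{ell}
For integers $d,m\ge1$ let
$$\Sigma=\{(z,w)\in\comp\times\comp^d\mid \operatorname{Im}z=|w|^{2m}\},$$
let $D$ be its complex tangent bundle, and let $F=|dw|$. This is a cone, with
$\pi=w$ and $\delta_t(z,w)=(t^{2m}z,tw)$. The inversion
$(z',w')=(-1/z,\,z^{-1/m}w)$, where $0\le\arg z\le\pi$, preserves
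$\Sigma\setminus\{0\}$ and $D$. On $D$ we have
$$dz=2im|w|^{2m-2}\sum_a\bar w_a\,dw_a,\qquad
dw'=z^{-1/m}\Bigl(dw-\frac{w\,dz}{mz}\Bigr).$$
As a function of $dw$, the expression in parentheses is the identity on
$w^\perp$ and multiplication by $\bar z/z$ on $\comp w$. So the inversion is
conformal. Gluing two copies of $\Sigma$ by it, we get a sub-Riemannian
conformal structure on $S^{2d+1}$, on which the dilations act essentially. The
step is $2m$ where $w=0$ and $2$ elsewhere. Hence these spheres are pairwise
inequivalent, and only the one with $m=1$ is equiregular. All of them satisfy
$(*)$ if $d\ge2$.

The underlying CR manifolds bound the classical domains $|z|^2+|w|^{2m}<1$,
cf.\ \cite{BP}. For $d=1$ the frame is Greiner's \cite{Gr}. A similar inversion
for Grushin-type metrics is studied in \cite{Mor}.
\end{example}

\begin{theorem}\label{main}
Let $(M,F)$ be a connected sub-Finsler manifold satisfying $(*)$. Then exactly
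one of the following holds.
\begin{enumerate}
\item The whole group $\Conf(M)$ preserves a metric $\lambda F$, with $\lambda$
smooth and positive.
\item $M$ is homeomorphic to $S^n$, the metric $F$ is sub-Riemannian, and the
complement of some point is conformally diffeomorphic to a sub-Minkowski space.
\item $M$ is conformally diffeomorphic to a sub-Minkowski cone, and every
conformal diffeomorphism is a homothety of this cone.
\end{enumerate}
In particular, if $F$ is not sub-Riemannian, then a complete conformal vector
field is either isometric for some $\lambda F$ or a homothetic field of a
sub-Minkowski cone.
\end{theorem}

The Riemannian case is the solution of the Lichnerowicz conjecture by Obata,
Alekseevskii, Ferrand and Schoen \cite{Ob,Al,Fe,Sch}. The Finsler case is due
to Matveev, Rademacher, Troyanov and Zeghib \cite{MRTZ} for complete vector
fields. Matveev and Troyanov \cite{MT} extended it to conformal diffeomorphisms
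of partially smooth Finsler metrics. For $D\ne TM$, analogous theorems were
proved by Schoen \cite{Sch} for strictly pseudoconvex CR manifolds and by
Frances \cite{Fr} for rank one parabolic geometries. Cowling and Ottazzi
\cite{CO} determined the conformal maps of Carnot groups, and conformal maps of
equiregular manifolds are studied in \cite{CCLO}. In all of these works the
growth vector is constant. Theorem~\ref{main} allows it to jump in any way, and
Example~\ref{ell} shows that further essential spheres then appear.

\begin{remark}
Let $D=TM$. In case 2 the metric is then Riemannian and conformally flat, hence
round by Kuiper's theorem. So we recover the theorem of \cite{MRTZ} for
$n\ge3$; on surfaces every sub-Finsler metric is Finsler, and there is nothing
to add. If $n$ is even, case 2 forces $D=TM$, since otherwise the Euler class
$e(TM)=e(D)\,e(TM/D)$ would vanish. Thus, under $(*)$, the round sphere is the
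only closed essential example of even dimension.
\end{remark}

As in \cite{MRTZ,MT}, we begin by averaging $F$ to a quadratic metric. Those
papers can then invoke the Riemannian theorem, whereas we have to prove its
sub-Riemannian counterpart. Near singular points the measure is not Ahlfors
regular and no Cartan connection is available. We use the following
substitutes.
\begin{itemize}
\item Conformal maps distort small balls by a bounded amount
(Section~\ref{balls}). This is proved by induction on the exponent of volume
growth.
\item Conformal maps satisfy a complete system of differential equations, also
at singular points (Section~\ref{system}). This carries smooth convergence from
one regular point to the whole manifold (Section~\ref{sequences}).
\end{itemize}
In the closed case, a short Hamiltonian argument at the point at infinity then
shows that the norm is Euclidean (Section~\ref{closed}).

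\section{Averaged sub-Riemannian metric and its blow-ups}

Let $\Delta_x\subset D_x$ be the unit ball of $F$, and let $\avg$ denote a mean
value. The formula
$$|\eta|^2=(k+2)\avg_{\xi\in\Delta_x}\eta(\xi)^2$$
defines a scalar product on $D_x^*$. Its dual $g$ is the Binet--Legendre metric
of \cite{MT}, taken in the fibres of $D$. It is smooth, it is natural under
linear isomorphisms, and $\lambda F$ gives $\lambda^2g$. So a conformal map of
$F$ is conformal for $g$, with the same factor. After a conformal change we may
assume that the Carnot--Carath\'eodory distance $d$ of $g$ is complete, hence
proper and geodesic.

Let $B(x,r)$ be the open balls of $d$, let $\nabla$ be the horizontal gradient,
and let $\mu$ be a smooth positive measure. We write $X_I$ for the iterated
brackets of a local orthonormal frame $X_1,\dots,X_k$, and $\lesssim$ for an
inequality up to a constant factor. The following facts hold uniformly for $x$
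in a compact set, on which the step is at most $s$, and for all small $r$.
\begin{itemize}
\item[(A)] $\mu B(x,r)$ is comparable to a function
$\Lambda(x,r)=\max_{n\le i\le ns}a_i(x)r^i$, with $i$ an integer and
$a_i\ge0$. In particular $\mu$ is doubling.
\item[(B)] For $B=B(x,r)$ and Lipschitz $u$,
$\avg_B|u-\avg_Bu|\lesssim r\,(\avg_B|\nabla u|^2)^{1/2}$.
\item[(C)] There is an embedding of the closed unit ball of $\R^n$, sending $0$
to $x$, whose image $\mathcal Z(x,r)$ satisfies
$B(x,\theta r)\subset\mathcal Z(x,r)\subset B(x,r)$ with a constant $\theta>0$.
In this chart the fields $r^{|I|}X_I$, $|I|\le s$, are uniformly bounded in
$C^\infty$ and span $\R^n$ uniformly.
\end{itemize}
Facts (A) and (C) are due to Nagel, Stein and Wainger \cite{NSW}; see
\cite[\S7.1]{SS} for this formulation. Fact (B) is due to Jerison \cite{Je}.

We need a smooth version of the tangent cones with moving base point, which
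were studied by Mohsen \cite{Moh}.

\begin{lemma}\label{blow}
Let $x_j\to p$ and $r_j\to0$, and let $X_i$ be an orthonormal frame near $p$.
For a subsequence there are a sub-Minkowski space $C$, a point $o\in C$, open
sets $\Omega_j$ exhausting $C$, and embeddings $\psi_j:\Omega_j\to M$ such that
$$\psi_j(o)=x_j,\qquad \psi_j^*(r_jX_i)\to Y_i\ \text{ in }C^\infty_{\rm loc}.$$
The norm of $C$ is $\|\xi\|=F(\sum\xi_iX_i(p))$. The distances $\psi_j^*d/r_j$
converge locally uniformly, and for each $R$ the balls $B(x_j,Rr_j)$ eventually
lie in the images of a fixed compact set. The space $C$ has step at most $s$
and inherits $(*)$. If $d(x_j,p)=O(r_j)$, it is a cone.
\end{lemma}

We call $(C,\psi_j)$ a \emph{blow-up} of $M$ with scales $r_j$.

\begin{proof}
Consider the Riemannian metrics near $p$ dual to
$\sum_{|I|\le s}r_j^{2|I|}X_I\otimes X_I$. By (C) they have uniformly bounded
geometry, and the fields $r_j^{|I|}X_I$ have bounded covariant derivatives of
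all orders. The Cheeger--Gromov compactness theorem gives a complete pointed
limit $(C,o)$, the maps $\psi_j$, and limit fields $Y_i$. These fields are
bounded, hence complete. Their brackets of length at most $s$ span $TC$, and
those of length $s+1$ vanish. The assertions on distances and balls follow,
since horizontal curves with bounded controls subconverge and Chow's theorem
holds uniformly in $j$.

Thus a simply connected nilpotent Lie group acts transitively on $C$. The image
under $\psi_j$ of a given loop lies in some $B(x_j,Rr_j)$, and by (C) it
contracts in $B(x_j,Rr_j/\theta)$. So $C$ is simply connected, the stabilizers
are connected, and $C$ is diffeomorphic to $\R^n$.

Choose $C^\infty$-bounded functions $\phi_{j,a}$ vanishing at $x_j$, with
$X_i\phi_{j,a}(x_j)=\delta_{ia}$. Then $\phi_{j,a}\circ\psi_j/r_j$ converges to
a function $\pi_a$ with $Y_i\pi_a=\delta_{ia}$. If $k=2$ and $(*)$ holds,
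choose also $\phi_j$ with $\phi_j=X_i\phi_j=0$ and $[X_1,X_2]\phi_j=1$ at
$x_j$. A limit $\phi$ of $\phi_j\circ\psi_j/r_j^2$ satisfies
$[Y_1,Y_2]\phi=1$. Since $[Y_1,Y_2]\pi=0$, this gives $(*)$ on $C$.

Finally, the dilations of privileged coordinates at $p$ give maps $\psi_j'$ of
the same kind. Their limit is the nilpotent approximation \cite{Be}, which is a
cone. If $d(x_j,p)=O(r_j)$, the maps $(\psi_j')^{-1}\psi_j$ keep $o$ in a
compact set and preserve the rescaled frames. So they subconverge to a
frame-preserving diffeomorphism from $C$ to this cone.
\end{proof}

\section{Distortion of balls}\label{balls}

For $f\in\Conf(M)$ put
$$L_f(x,r)=\max_{d(x,y)\le r}d(f(x),f(y)),\qquad
l_f(x,r)=\min_{d(x,y)\ge r}d(f(x),f(y)).$$
The pair $(f,x)$ is \emph{$(K,\delta)$-admissible} if $x$ and $f(x)$ lie in $K$
and some point $a$ satisfies $d(x,a)\ge\delta$ and $d(f(x),f(a))\ge\delta$.
Then $(f^{-1},f(x))$ is admissible too. If $M$ is not compact, such a point $a$
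always exists.

\begin{proposition}\label{round}
For every compact $K\subset M$ and every $\delta>0$ there is $H$ such that
\begin{equation}\label{eq:round}
\min\{L_f(x,2r),1\}\le H\,l_f(x,r)
\end{equation}
for all $(K,\delta)$-admissible pairs $(f,x)$ and all $0<r\le1/H$.
\end{proposition}

Since $l_f\le L_f$, inequality \eqref{eq:round} can be iterated. It gives
$\min\{L_f(x,2^mr),1\}\le H^ml_f(x,r)$ as long as the radii stay in the allowed
range.

The use of capacities for this purpose goes back to Ferrand \cite{Fe}. The
discretization and the chain of balls below follow Heinonen and Koskela
\cite{HK1,HK2}. Their spaces have a single exponent of volume growth, while we
shall go through all the exponents in turn.

\begin{proof}
Fix a relatively compact open set $U\supset K$. After multiplying $g$ by a
constant, (A)--(C) hold for centres in $U$ and radii up to $10$.

The function $\log\Lambda(x,r)$ is convex and piecewise linear in $\log r$,
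with integer slopes. For an integer $1\le Q\le ns$, define $\tau_Q(x)\in[0,1]$
by requiring the slopes to be at most $Q$ for $r<\tau_Q(x)$ and at least $Q+1$
for $\tau_Q(x)<r<1$. Let $c>0$ be small. If $\tau=\tau_Q(x)>0$ and
$d(x,y)\le c\tau$, then $\tau_Q(y)\ge c\tau$. Otherwise we would have
$$\Lambda(y,\tau)/\Lambda(y,c\tau)\ge c^{-Q-1},\qquad
\Lambda(x,\tau)/\Lambda(x,c\tau)\le c^{-Q},$$
whereas by doubling the two quotients are comparable independently of $c$.
Hence the $1$-Lipschitz function
$$\rho_Q(y)=\sup_{x\in U}\bigl(c\,\tau_Q(x)-d(x,y)\bigr)$$
lies between $c\tau_Q$ and $\tau_Q$. For $0<t\le t'\le1$ we obtain
\begin{align}
\mu B(y,t)&\gtrsim(t/t')^Q\,\mu B(y,t')&&\text{if }t'\le\rho_Q(y),\label{v1}\\
\mu B(y,t)&\lesssim(t/t')^Q\,\mu B(y,t')&&\text{if }t\gtrsim\rho_{Q-1}(y).\label{v2}
\end{align}

Let $(P_Q)$ be the following statement: \emph{for all compact $K\subset U$ and
all $\delta>0$ there is $H$ such that \eqref{eq:round} holds for admissible
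pairs and $0<r\le\rho_Q(x)/H$.} It is vacuous for $Q=1$, since $\rho_1=0$. For
$Q=ns$ it gives the proposition, since $\rho_{ns}\ge c$. So let $Q\ge2$ and
assume $(P_{Q-1})$. Let $H_0\ge1$ be its constant for $(K_1,\delta/2)$, where
$K_1\subset U$ is a compact neighbourhood of $K$.

We first show that there is an integer $A$ such that all admissible pairs
satisfy
\begin{equation}\label{weak}
\min\{L_f(x,r),1\}\le A\,l_f(x,A^3r)\qquad\text{for }0<r\le\rho_Q(x)/A^5.
\end{equation}
Suppose that this fails for a large $A$. The implied constants below do not
depend on $A,f,x,r$. Put $x'=f(x)$, $h=f^{-1}$ and $\ell=l_f(x,A^3r)$. Then
$\ell<1/A$, and the connected set $E_0=f(\overline B(x,r))$ leaves
$B(x',A\ell)$.

\medskip\noindent\emph{Step 1: two continua and a test function.}
Let $\mathcal Z=\mathcal Z(x,A^3r)$. The connected set
$E_1=f(\partial\mathcal Z)$ meets $\overline B(x',\ell)$, because this ball
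contains points both inside and outside $f(\mathcal Z)$. The complement of
$\mathcal Z(x',2\ell/\theta)$ is connected. It meets
$E_0\subset f(\mathcal Z)$, and by admissibility it meets the complement of
$f(\mathcal Z)$. So it meets $E_1$. Thus both $E_0$ and $E_1$ meet every sphere
about $x'$ with radius in $[\ell,2\ell]$. The function
$$u(y)=\min\Bigl\{1,\ \frac1{\log A}\log^+\frac{d(x,h(y))}{Ar}\Bigr\}$$
equals $0$ on $E_0$ and $1$ on $E_1$.

Put $w=\rho_{Q-1}(x')/H_0$. If $w>0$, let $t=\min\{w,\ell\}$. Then
$l_h(x',t)\le r$, so $(P_{Q-1})$ gives $L_h(x',2t)\le H_0r$. But
$L_h(x',\ell)\ge A^3r$. We conclude that in all cases $w<\ell/2$, and that
$u=0$ on $B(x',2w)$.

\medskip\noindent\emph{Step 2: a covering with small energy.}
Let $\varrho(y)=\max\{\rho_{Q-1}(y)/(1000H_0),\varepsilon\}$. Here
$\varepsilon\in(0,\ell/40)$ is so small that $u=0$ on $B(x',22\varepsilon)$ and
$L_h(z,20\varepsilon)\le200\,l_h(z,\varepsilon/5)$ for $z\in K_1$. This is
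possible because $\lambda_h$ is continuous. The function $\varrho$ is
$10^{-3}$-Lipschitz, and $\varrho\le\ell/40$ on $B(x',20\ell)$.

Take a maximal family of points $y_i\in B(x',20\ell)$ for which the balls
$B(y_i,r_i/5)$, $r_i=\varrho(y_i)$, are disjoint. The balls $B_i=B(y_i,r_i)$
cover $B(x',20\ell)$, and the balls $10B_i$ have bounded overlap. By
$(P_{Q-1})$, or by the choice of $\varepsilon$,
\begin{equation}\label{cell}
\min\{L_h(z,20r_i),1\}\lesssim l_h(z,r_i/5)
\end{equation}
whenever $z\in10B_i$ and $(h,z)$ is $(K_1,\delta/2)$-admissible. The latter
condition holds as soon as $h(z)$ is close to $x$.

Let $\omega_i$ be the oscillation of $u$ on $10B_i$, and put
$s_i=\diam h(10B_i)$ and $d_i=d(x,h(10B_i))$. Consider an index with
$\omega_i>0$. Then $d(x',10B_i)\ge r_i$, since otherwise $10B_i$ lies in
$B(x',22\varrho(x'))$, where $u=0$. Hence \eqref{cell} gives
$$\min\{s_i,1\}\lesssim d(x,h(z))$$
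for each admissible $z\in10B_i$. Some $z\in10B_i$ satisfies
$Ar<d(x,h(z))<A^2r$. Therefore $s_i\lesssim A^2r\le A^{-3}$, and so all points
of $10B_i$ are admissible. It follows that
$$s_i\lesssim d_i,\qquad Ar\lesssim d_i\le A^2r,\qquad
\omega_i\le\frac{s_i}{d_i\log A}.$$
By \eqref{cell}, the disjoint sets $h(B(y_i,r_i/5))$ contain balls about
$h(y_i)$ of radius comparable to $s_i$. Those with $t\le d_i<2t$ lie in a ball
about $x$ of radius $\lesssim t\le\rho_Q(x)/A^3$. Comparing volumes by
\eqref{v1}, we get $\sum s_i^Q\lesssim t^Q$ for these indices. There are
$\lesssim\log A$ dyadic ranges for $d_i$. So the measure $\nu$ which gives mass
$\omega_i^Q$ to each $y_i$ has total mass
\begin{equation}\label{mass}
|\nu|\lesssim(\log A)^{1-Q}.
\end{equation}

\medskip\noindent\emph{Step 3: the energy is bounded below.}
Take a partition of unity $\chi_i$ on $B(x',20\ell)$, with $\chi_i$ supported
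in $2B_i$ and $|\nabla\chi_i|\lesssim1/r_i$. Put $v=\sum u(y_i)\chi_i$. On
$5B_i$ we have $|v-u(y_i)|\le\omega_i$ and $|\nabla v|\lesssim\omega_i/r_i$.

Let $B=B(z,t)$, where $d(x',z)\le2\ell$ and $\varrho(z)\le t\le3\ell$. If $B_i$
meets $B$, then $r_i\le2t$, and \eqref{v2} gives
$\mu B_i\lesssim(r_i/t)^Q\mu B$. So (B) and H\"older's inequality yield
\begin{equation}\label{poin}
\avg_B|v-\avg_Bv|\lesssim\nu\bigl(B(z,3t)\bigr)^{1/Q}.
\end{equation}
Push $\nu$ forward to $\R$ by $d(x',\cdot)$ and apply the weak type maximal
inequality. We find $t_0\in[\ell,2\ell]$ such that
$\nu(B(z,t))\lesssim|\nu|\,t/\ell$ for all $t>0$ and all $z$ with
$d(x',z)=t_0$. For such a point $z$, sum \eqref{poin} over the balls
$$B(x',3\ell)\supset B(z,\ell)\supset B(z,\ell/2)\supset\cdots,$$
stopping at a radius in $[\varrho(z),2\varrho(z))$. The last ball lies in some
$5B_i$, so $|v-u(z)|\le2|\nu|^{1/Q}$ on it. We obtain
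$$|u(z)-\avg_{B(x',3\ell)}v|\lesssim|\nu|^{1/Q}.$$
By Step 1 we may take $z$ in $E_0$ and also in $E_1$. Hence $|\nu|\gtrsim1$,
which contradicts \eqref{mass} for large $A$. This proves \eqref{weak}.

\medskip\noindent\emph{Step 4: proof of $(P_Q)$.}
Let $A$ be the constant of \eqref{weak} for $(K_1,\delta/2)$, and let $H$ be
much larger than $(2A+1)^{4A^3}$. Let $r\le\rho_Q(x)/H$. We may assume that
$\ell:=l_f(x,r)\le1/H$. Choose $b$ with $d(x,b)\ge r$ and $d(f(x),f(b))=\ell$.
Put $t=r/(2A^3)$ and
$$e_m=\diam f\bigl(\{b\}\cup\overline B(x,mt)\bigr),\qquad e_0=\ell.$$
Each $y\in\overline B(x,mt)$ has distance at least $r/2$ from $x$ or from $b$.
So $l_f(y,r/2)\le e_m$, and \eqref{weak} gives $L_f(y,t)\le Ae_m$. Thus
$e_{m+1}\le(2A+1)e_m$. For $m<4A^3$ and $H$ large, this recursion keeps
$Ae_m<1$ and all the pairs $(f,y)$ admissible, so the use of \eqref{weak} is
justified. Hence $L_f(x,2r)\le(2A+1)^{4A^3}\ell$.
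\end{proof}

\section{A complete system for conformal maps}\label{system}

In this section, convergence of sub-Riemannian metrics means
$C^\infty_{\rm loc}$ convergence of local orthonormal frames. The $N$-jet of a
map $f$ at $x$, including $x$ and $f(x)$, is denoted by $J^Nf(x)$.

\begin{proposition}\label{complete}
There is $N=N(n,s)$ with the following property. Let $g_j\to g_\infty$ and
$g'_j\to g'_\infty$ be sub-Riemannian metrics, where the limits satisfy $(*)$
and have step at most $s$. Let $J$ be an invertible $N$-jet whose linear part
is conformal from $g_\infty$ to $g'_\infty$. Then there are a neighbourhood
$\mathcal U$ of $J$ and smooth maps $P_j$ on $\mathcal U$, for all large
$j\le\infty$, such that $P_j\to P_\infty$ smoothly and every local conformal
diffeomorphism $f$ from $g_j$ to $g_j'$ satisfies
$$J^{N+1}f(x)=P_j\bigl(J^Nf(x)\bigr)\qquad\text{whenever }J^Nf(x)\in\mathcal U.$$
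\end{proposition}

The proof is modelled on the use of Segre sets and complete systems in CR
geometry \cite{BER,Eb}. The Segre varieties are replaced by complex null
geodesics, cf.\ \cite{LB}, which for smooth metrics exist only formally.

Let $\mathcal O$ be the ring of complex functions of
$y=(x,\zeta)\in\R^n\times\comp^e$, defined near a given point, which are smooth
in $x$ and holomorphic in $\zeta$. Vector fields and differential operators are
built from $\partial_x$ and $\partial_\zeta$ with coefficients in $\mathcal O$.

\begin{lemma}\label{blocks}
Suppose that the brackets of length at most $t$ of the vector fields
$Z_1,\dots,Z_l$ span all directions $\partial_x,\partial_\zeta$ at the given
point. Then every differential operator is, near this point, a finite
$\mathcal O$-linear combination of products
$Z_{i_1}^{K_1}\cdots Z_{i_m}^{K_m}$. The exponents $K_a\ge0$ are arbitrary, but
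$m$ depends only on $n+e$ and $t$. The coefficients can be chosen to depend
continuously on the $Z_i$ in the $C^\infty$ topology.
\end{lemma}

\begin{proof}
We work over the ring $\mathcal R$ of formal Laurent series in $\varepsilon$
with coefficients in $\mathcal O$. Choose $n+e$ brackets forming a frame, and
for each of them write
$$(e^{\varepsilon\ad Z_{i_1}}-1)\cdots(e^{\varepsilon\ad Z_{i_r}}-1)Z_i
=\varepsilon^r\bigl([Z_{i_1},\dots,[Z_{i_r},Z_i]\dots]+O(\varepsilon)\bigr).$$
These series form a basis of the vector fields over $\mathcal R$. Expanding the
left-hand sides, we get a bounded number of generators $W_1,\dots,W_b$ of this
module. Each has the form $EZ_iE^{-1}$, where $E$ is a product of fewer than
$t$ exponentials $e^{\varepsilon Z_a}$.

By induction on the order, every differential operator is a finite
$\mathcal R$-linear combination of ordered monomials
$W_1^{K_1}\cdots W_b^{K_b}$. Each coefficient of the series
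$(EZ_iE^{-1})^K=EZ_i^KE^{-1}$ is a finite linear combination of products of at
most $2t-1$ powers of the $Z_a$. Taking the coefficient of $\varepsilon^0$
gives the required formula. The only function by which we divided is the
determinant of the chosen frame, and continuity follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{complete}]
We omit the index $j$, since all choices below are open conditions and all
formulas depend continuously on the frames. Primes refer to the target.

\medskip\noindent\emph{Rank $k\ge3$.}
For a complex covector $\eta$ put $u_i=\eta(X_i)$, and let
$$\mathcal N=\Bigl\{(x,\eta)\ \Big|\ \sum u_i^2=0,\ u\ne0\Bigr\}.$$
We work near a point of $\mathcal N$ over the source of $J$. We use coordinates
$y=(x,\zeta)$, where $\zeta$ consists of $n-1$ of the components of $\eta$. The
Hamiltonian vector field $Z$ of $\frac12\sum u_i^2$ is tangent to $\mathcal N$,
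and it projects to $\sum u_iX_i$. If $v$ is a vertical field, then $[v,Z]$
projects to $\sum(vu_i)X_i$. Here $vu$ is an arbitrary vector of $u^\perp$, the
orthogonal space for the complex bilinear form. Since $\dim u^\perp=k-1\ge2$,
\begin{equation}\label{twist}
[Z,v]\notin\operatorname{span}(Z,\partial_\zeta)\qquad\text{for some vertical }v.
\end{equation}
Moreover $u\cdot v'vu=-(v'u)\cdot(vu)$ is nonzero for suitable vertical $v,v'$,
as the form has rank $k-2$ on $u^\perp$. So the projections of the brackets of
length at most three span $D\otimes\comp$ at least. Thus $Z$ and the
$\partial_{\zeta_a}$ satisfy the hypothesis of Lemma~\ref{blocks} with $t=3s$.

A conformal map $f$ lifts to the map
$\tilde f(x,\eta)=(f(x),\eta\circ df_x^{-1})$ from $\mathcal N$ to
$\mathcal N'$. The cotangent lift is symplectic and rescales the Hamiltonian,
so $d\tilde f(Z)=\beta Z'$ for some function $\beta$. Complete $Z$ to a frame
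by the fields $\partial_{\zeta_a}$ (block $1$) and by further fields (block
$2$), and do the same on $\mathcal N'$. Let $A$, $B$, $B'$ be the matrices of
$d\tilde f$, $\ad Z$, $\ad Z'$ modulo $Z$ and $Z'$, with images written as
rows. Naturality of the bracket gives
$$ZA=BA-\beta A\,B'(\tilde f).$$
Since $\tilde f$ maps fibres to fibres, $A_{12}=0$ and $A_{11}$ is invertible.
The $(1,2)$ block of this equation therefore reads
$$\beta\,B'_{12}(\tilde f)=A_{11}^{-1}B_{12}A_{22}.$$
By \eqref{twist}, some entry of $B'_{12}$ is nonzero. So $\beta$ is a function
of $y$ and $w=(\tilde f,A)$, and we obtain a closed equation
\begin{equation}\label{ode}
Zw=\Theta(y,w).
\end{equation}
The function $\Theta$ does not depend on $f$. It is smooth in its real
arguments $x$ and $f(x)$, and holomorphic in the others.

Consider two classes of expressions, formed with functions that are independent
of $f$, smooth in their real arguments and holomorphic in their complex ones.
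The class $\mathcal F_r$ consists of functions of $\zeta$ and $J^rf(x)$. The
class $\mathcal G_r$ consists of functions of $y$ and of the derivatives of $w$
of order at most $r$. Since $w$ contains $f$ and is computed from $\zeta$ and
$J^2f$, we have $\mathcal F_r\subset\mathcal G_r\subset\mathcal F_{r+2}$. The
class $\mathcal F_r$ is stable under $\partial_\zeta$. The class $\mathcal G_r$
is stable under $Z$, because by \eqref{ode}
$$Z\partial^\alpha w=\partial^\alpha\bigl(\Theta(y,w)\bigr)+[Z,\partial^\alpha]w,$$
and $[Z,\partial^\alpha]$ has order at most $|\alpha|$.

Consequently an \emph{arbitrary} power of $Z$ or of $\partial_{\zeta_a}$ maps
$\mathcal F_r$ into $\mathcal F_{r+2}$. By Lemma~\ref{blocks}, all derivatives
of $f$ belong to $\mathcal F_N$ with $N=2m$. The resulting expressions are
defined on a neighbourhood of $J$, since they are polynomial in the derivatives
of $f$ of order at least two. Fixing $\zeta$ and taking real parts gives $P$.

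\medskip\noindent\emph{Rank $k=2$.}
We use no variables $\zeta$, and take $Z=X_1+iX_2$. After changing the sign of
$X_2'$ if necessary, conformal maps with jets near $J$ satisfy
$df(Z)=\beta Z'$. Let block $1$ consist of $\bar Z$. Condition $(*)$ says that
$[Z,\bar Z]\notin\operatorname{span}(Z,\bar Z)$, and this replaces
\eqref{twist}. The same computation, with $w=(f,A)$, shows that all powers of
$Z$ map $\mathcal F_r$ into $\mathcal F_{r+2}$. By conjugation so do all powers
of $\bar Z$. Now apply Lemma~\ref{blocks} to $Z$ and $\bar Z$.
\end{proof}

\begin{remark}\label{cons}
We shall use two consequences for conformal maps $f_j$ from $g_j$ to $g'_j$.

(a) Suppose that, over each compact set, the $N$-jets of the $f_j$ stay in a
compact set of invertible jets. Differentiating the system then bounds all
derivatives. So a subsequence converges in $C^\infty_{\rm loc}$ to a conformal
local diffeomorphism.

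(b) Suppose that $g_\infty=g'_\infty$, and that $J^Nf_j$ tends to the jet of
the identity at one point. Along a path from this point, the system is an
ordinary differential equation for $J^Nf_j$, and the identity solves the limit
equation. So $J^Nf_j$ tends to the jet of the identity along the path, as far
as $f_j$ is defined. This is uniform for paths of bounded Riemannian length in
a compact set.
\end{remark}

\section{Sequences of conformal diffeomorphisms}\label{sequences}

From now on $M$ is connected and satisfies $(*)$.

\begin{proposition}\label{seq}
Suppose that the maps $f_j\in\Conf(M)$ send a fixed nonempty open set into a
fixed compact set. Then a subsequence has one of the following properties.
\begin{itemize}
\item[(i)] It converges in $\Conf(M)$.
\item[(ii)] There is a blow-up $(C,\psi_j)$, with scales $s_j\to0$, such that
$f_j^{-1}\circ\psi_j$ converges in $C^\infty_{\rm loc}$ to a conformal
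embedding $\Psi:C\to M$. Its image is $M$ if $M$ is not compact, and the
complement of a point if $M$ is compact. Locally uniformly on this image, $f_j$
tends to a constant and $\lambda_{f_j}=O(s_j)$.
\end{itemize}
\end{proposition}

\begin{proof}
We pass to subsequences freely. If $M$ is not compact, put $M^*=M$. If it is
compact, fix three distinct points $a^1,a^2,a^3$ and let
$f_j^{-1}(a^i)\to b^i$. At most one point of $M$ coincides with two of the
$b^i$; remove it, if it exists, to get $M^*$. A point $f_j(y)$ can be close to
at most one $a^i$. Hence in both cases each point of the connected set $M^*$
has a neighbourhood on which the pairs $(f_j,y)$ are admissible with a uniform
$\delta$, for large $j$, provided that $f_j(y)$ stays in a compact set.

\medskip\noindent\emph{Step 1: a uniform limit on a ball.}
Choose a small closed ball $B\subset M^*$, with centre $x_0$, which lies in the
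given open set and has constant growth vector. If $\diam f_j(B)$ is bounded
below, put $C=M$, $\psi_j=\mathrm{id}$ and $s_j=1$. Otherwise let
$s_j=\diam f_j(B)\to0$, and let $(C,\psi_j)$ be a blow-up at the points
$f_j(x_0)$ with these scales. Put $\phi_j=\psi_j^{-1}\circ f_j$ and
$g_j=s_j^{-2}\psi_j^*g$.

By Proposition~\ref{round}, for $x,a,b\in B$ the inequality $d(x,a)\le d(x,b)$
implies
$$d(f_j(x),f_j(a))\lesssim d(f_j(x),f_j(b)).$$
Embeddings of a connected doubling space into a doubling space with this
property are quasisymmetric, with uniform control \cite[Theorem~10.19]{He}. The
diameters of the sets $\phi_j(B)$ are bounded above and below. So $\phi_j$
converges uniformly to a quasisymmetric embedding $\phi:B\to C$.

By invariance of domain, $\phi(\operatorname{int}B)$ contains the closure of a
small open set $W$ near which the growth vector of $C$ is constant. By Margulis
and Mostow \cite{MM}, a quasiconformal homeomorphism between equiregular
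manifolds induces an isomorphism of the tangent Carnot groups at almost every
point. So $W$ and $B$ have the same growth vector. For large $j$ we have
$W\subset\phi_j(B)$, by degree theory. Hence on $W$ all the metrics $g_j$
\emph{and their limit} have the same constant growth vector.

\medskip\noindent\emph{Step 2: smooth convergence near one point.}
Choose a small ball $B'\subset B$ with $\phi(\overline{B'})\subset W$. Let
$a_j$ be the matrix of $df_j|_D$ in fixed orthonormal frames $X_i$, $X'_i$, and
put
$$S_j(x)=\max_{1\le m\le sN}\ \max_{i_1,\dots,i_m}
\Bigl(\frac{|X_{i_1}\cdots X_{i_m}a_j|(x)}{\lambda_{f_j}(x)}\Bigr)^{1/m}.$$
Here $s$ bounds the step on the compact sets concerned. For a function $u$ we
have $X_i(u\circ f_j)=\sum_l(a_j)_{il}(X'_lu)\circ f_j$. Also, every derivative
of order at most $N$ is a combination of horizontal derivatives of order at
most $sN$. These remarks apply to the inverse maps and to the rescaled metrics
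as well. So a bound for $S_j$, together with two-sided bounds for the conformal
factor, confines the $N$-jets to a compact set of invertible jets, as long as
the source and target points stay in compact sets.

We claim that $\max_{\overline{B'}}S_j(x)\,d(x,\partial B')$ does not tend to
infinity, and we use Zalcman's rescaling \cite{Za}. Suppose that it does, let
$x_j$ be a maximum point, and put $r_j=1/S_j(x_j)\to0$. For each $R$ and large
$j$ we have $S_j\le2/r_j$ on $B(x_j,Rr_j)$, and hence
$|\nabla\log\lambda_{f_j}|\lesssim1/r_j$ there. Put
$t_j=r_j\lambda_{f_j}(x_j)$. Then $t_j\lesssim l_{f_j}(x_j,r_j)=o(s_j)$, by the
equicontinuity of the $\phi_j$. Blow up the source at $x_j$ with scales $r_j$,
and the target at $f_j(x_j)$ with scales $t_j$. By Remark~\ref{cons}(a), the
rescaled maps converge to a conformal local diffeomorphism $G\to G'$ between
the two blow-ups. Its matrix is not constant, since its function $S$ equals $1$
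at the base point.

Both $G$ and $G'$ are Carnot groups. Indeed, by Step 1, locally on $W$ a single
choice of brackets gives a frame adapted to the flag $D\subset D^2\subset\cdots$
for all the $g_j$ and their limit. After rescaling by $t_j/s_j\to0$, the
structure functions of this frame tend to the structure constants of a
stratified algebra. The same holds in the source. The limit map induces a
graded isomorphism which is conformal on the first layer, so we may identify
$G'$ with $G$. By Cowling and Ottazzi \cite[Theorem~4.1]{CO}, a local conformal
map of a Carnot group of dimension at least three is either affine or a
M\"obius transformation of a rank one boundary $G\cup\{\infty\}$. A M\"obius
transformation which maps all of $G$ into $G$ fixes $\infty$, so it is affine
too. Affine maps have constant matrix, and this contradiction proves the claim.

Thus, along a subsequence, $S_j$ is bounded near the centre $x_1$ of $B'$, and
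$\lambda_{f_j}$ is comparable to $\lambda_{f_j}(x_1)$ there. Since $\phi$ is an
embedding, $\lambda_{f_j}(x_1)$ is comparable to $s_j$. By
Remark~\ref{cons}(a), $\phi_j$ converges smoothly near $x_1$ to a local
diffeomorphism.

\medskip\noindent\emph{Step 3: smooth convergence everywhere.}
Put $\Psi_j=f_j^{-1}\circ\psi_j$. The maps
$$h_{ij}=\Psi_i^{-1}\circ\Psi_j=\psi_i^{-1}\circ f_i\circ f_j^{-1}\circ\psi_j$$
are conformal from $g_j$ to $g_i$. Their $N$-jets at $\phi(x_1)$ tend to that
of the identity as $i,j\to\infty$. Along a path in $\Omega_j$, the map $h_{ij}$
remains defined as long as its values stay in a compact subset of $\Omega_i$.
So by Remark~\ref{cons}(b), on each compact subset of $C$ the maps $h_{ij}$ are
eventually defined and tend to the identity in $C^N$.

Write $\Psi_j=\Psi_i\circ h_{ij}$ with $i$ large and fixed. Then
Remark~\ref{cons}(a) shows that $\Psi_j$ subconverges to a local diffeomorphism
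$\Psi:C\to M$. It is injective because the $\Psi_j$ are. It is conformal for
the sub-Finsler metrics because $\psi_j^*F/s_j$ tends to the metric of $C$.

If $s_j=1$, the same argument applied to $f_i^{-1}\circ f_j$ shows that $f_j$
subconverges too, and we have (i).

\medskip\noindent\emph{Step 4: the image.}
Let $s_j\to0$. On $\Psi(C)$ we have $\phi_j\to\Psi^{-1}$ in
$C^\infty_{\rm loc}$, which gives the last sentence of (ii). Let $x\in M^*$ lie
in the closure of $\Psi(C)$. Let $r$ be a small radius allowed by
Proposition~\ref{round} near $x$, and take $y\in\Psi(C)$ with $d(x,y)<r$. For
some small $t$ we have $L_{f_j}(y,t)=O(s_j)$. Iterating \eqref{eq:round} gives
$L_{f_j}(y,r)=O(s_j)$. Hence $x=\Psi_j(z_j)$ with $z_j$ in a compact subset of
$C$, and so $x\in\Psi(C)$.

Since $x_1\in\Psi(C)$ and $M^*$ is connected, we get $M^*\subset\Psi(C)$. If
$M$ is compact, then $\Psi(C)\ne M$, so exactly one point is omitted.
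\end{proof}

\section{Proof of Theorem \ref{main}}

There are two possibilities.

\medskip\noindent\textbf{Proper case.}
For every compact $K$, the set $\{f\mid f(K)\cap K\ne\emptyset\}$ is compact in
$\Gamma=\Conf(M)$. Then $\Gamma$ is locally compact and acts properly. So there
is a smooth function $\chi\ge0$ which vanishes identically on no orbit and
whose support meets each set $\Gamma K$ in a compact set. Using a right Haar
measure, put
$$\lambda(x)=\int_\Gamma\chi(f(x))\,\lambda_f(x)\,df .$$
This function is smooth and positive, and
$\lambda(h(x))\lambda_h(x)=\lambda(x)$ for $h\in\Gamma$. So $\Gamma$ preserves
$\lambda F$, which is statement 1.

\medskip\noindent\textbf{Nonproper case.}
There is a sequence $f_j$ without convergent subsequences, and there are points
$x_j$ such that $x_j$ and $f_j(x_j)$ converge. We claim that a subsequence of
$f_j$ or of $f_j^{-1}$ satisfies the hypothesis of Proposition~\ref{seq}. This
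is clear for compact $M$. Otherwise apply Proposition~\ref{round} with a fixed
small $r$. Either $L_{f_j}(x_j,r)\le1$, or $l_{f_j}(x_j,r)\ge1/H$, and in the
latter case $f_j^{-1}$ maps $B(f_j(x_j),1/H)$ into $B(x_j,r)$. This proves the
claim. So we may assume that $f_j$ is as in Proposition~\ref{seq}(ii).

\subsection{Case 1: $M$ is not compact}

Now $f_j$ tends to a constant $p$ and $\lambda_{f_j}\to0$, locally uniformly on
$M$. So some $f=f_j$ is a contraction of $\overline B(p,1)$, and it has a fixed
point $o$ with $\lambda_f(o)<1$. Apply Proposition~\ref{seq} to the powers
$f^j$. Their conformal factors at $o$ tend to zero, so (ii) holds, and $M$ is
conformally diffeomorphic to a blow-up $C$. The points
$\psi_j^{-1}(o)=\psi_j^{-1}(f^j(o))$ converge in $C$. Thus the base points of
the blow-up are at distance $O(s_j)$ from $o$, and $C$ is a cone by
Lemma~\ref{blow}.

Identify $M$ with this cone, and now let $o$ be the fixed point of its
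dilations. Given $h\in\Conf(M)$, put
$$h_j=\delta_{1/t_j}\circ h\circ\delta_j,\qquad
t_j=\max_{\overline B(o,j)}d(o,h(\cdot))\to\infty .$$
The map $h_j$ sends $\overline B(o,1)$ into itself, the image reaches the unit
sphere, and $h_j(o)\to o$. So no subsequence tends to a constant. By
Proposition~\ref{seq}, a subsequence converges in $\Conf(M)$. Along it, for
every $x$,
$$\frac{\lambda_h(x)}{\lambda_h(o)}
=\frac{\lambda_{h_j}(\delta_{1/j}x)}{\lambda_{h_j}(o)}\longrightarrow1 .$$
Hence $h$ is a homothety, and statement 3 holds.

\subsection{Case 2: $M$ is compact}\label{closed}

We identify the complement of a point $q$ with a sub-Minkowski space $C$. Then
$M$ is the one-point compactification of $\R^n$, so it is homeomorphic to
$S^n$. It remains to show that $F$ is sub-Riemannian.

On the covectors $\eta\in T_x^*M$ with $\eta|_{D_x}\ne0$, consider the smooth
functions
$$\kappa_m(\eta)=|\eta|^{-m}\avg_{\xi\in\Delta_x}\eta(\xi)^m,\qquad m=1,2,\dots$$
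They depend only on the conformal class of $F$. If all of them are constant on
the fibre over $x$, then the Fourier transform of the indicator function of
$\Delta_x$ is radial, so the norm at $x$ is Euclidean. The set of values of
$\kappa_m$ on a fibre is the same at all points of $C$, and by continuity also
at $q$.

Suppose that $F$ is not sub-Riemannian. Then some $\kappa=\kappa_m$ is not
constant on the fibre over $q$. Choose a smooth function $u$ on $M$ such that
$\kappa$ is defined at $du_q$ and has nonzero fibre derivative there. The
trajectory of the Hamiltonian flow of $\kappa$ through $du_q$ then projects to
a curve with nonzero velocity at $q$. So there are $\tau>0$, an open
neighbourhood $V$ of $q$ and a compact set $K\subset C$ with the following
property: for $x\in V$, the trajectory through $du_x$ exists on $[-\tau,\tau]$,
and its projection $\gamma_x$ satisfies $\gamma_x(\pm\tau)\in K$.

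The map $\pi:C\to\R^k$ is a surjective submersion. Choose $b\in\R^k$ with
$$|b|>\max_{K\cup(M\setminus V)}|\pi| .$$
The set $\pi^{-1}(b)\cup\{q\}$ is compact and lies in $V$. The function $u$
attains its maximum or its minimum over this set at some point $x\ne q$. At
this point $du_x=\sum c_i\,d\pi_i$ for some $c\in\R^k\setminus\{0\}$.

Over $C$ we have $\kappa(\eta)=\kappa^0(\eta(Y_1),\dots,\eta(Y_k))$ for a fixed
function $\kappa^0$. So $\kappa$ is constant on the graph of the closed form
$\sum c_i\,d\pi_i$. This graph is Lagrangian, and hence it is invariant under
the Hamiltonian flow. Therefore $\gamma_x$ is an integral curve of the complete
field $\sum e_iY_i$, where $e$ is the gradient of $\kappa^0$ at $c$. It follows
that $\pi(\gamma_x(t))=b+te$, and so
$$b=\tfrac12\bigl(\pi(\gamma_x(\tau))+\pi(\gamma_x(-\tau))\bigr).$$
Both points $\gamma_x(\pm\tau)$ lie in $K$, which contradicts the choice of
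$b$. Thus statement 2 holds.

\subsection{The three statements exclude each other}\label{excl}

Statements 2 and 3 are clearly incompatible. The dilations of a cone contract
it to a point, so 3 excludes 1.

Assume 2, and write $M\setminus\{q\}=C$. Let $T\ne0$ be a central element of
the Lie algebra generated by the $Y_i$. Its flow preserves the $Y_i$, so it is
conformal and $T$ has no zeros. Its orbits are properly embedded lines, because
connected subgroups of a simply connected nilpotent group are closed and simply
connected.

Apply Proposition~\ref{complete}, at the jet of the identity at $q$, to the
flow of $T$, and differentiate at time zero. On a punctured neighbourhood of
$q$, this expresses $J^{N+1}T$ linearly in terms of $J^NT$, with coefficients
that are smooth across $q$. Gronwall's inequality along rays bounds $J^NT$, and
the equation then bounds all derivatives of $T$. So $T$ extends to a smooth
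conformal field on $M$. All its orbits tend to $q$, so 1 fails.
Theorem~\ref{main} follows. \qed

\section{Conclusion}

Under $(*)$, the rigidity found in \cite{MRTZ} survives both the passage to a
distribution and the presence of singular points: a metric with a non-Euclidean
norm can have an essential conformal group only on a cone. What changes is the
list of closed models. We leave two questions open.

The first concerns rank two distributions with a point where $D^2_x=D_x$, in
dimension $n\ge3$. These are the only sub-Finsler structures of dimension at
least two covered neither by Theorem~\ref{main} nor by \cite{MRTZ,MT}.
Section~\ref{balls} and the Hamiltonian argument of Section~\ref{closed} do not
use $(*)$, but Proposition~\ref{complete} is false without it. To see this,
take $d=1$ in Example~\ref{ell}. Off the line $w=0$, the map
$(z,w)\mapsto(z,w^2)$ is a conformal covering from the model with $m=2$ to the
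model with $m=1$, the Heisenberg group. A noncentral infinitesimal translation
pulls back to a conformal field which is unbounded near this line. A complete
system would forbid this, as in Section~\ref{excl}.

The second is to list the spheres of statement 2. They include the boundaries
of the rank one symmetric spaces and the ellipsoids of Example~\ref{ell}. We do
not know whether there are others, nor whether the sub-Minkowski space in
statement 2 can always be taken to be a cone.

\end{document}
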